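\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\def\C{\mathbb C}\def\R{\mathbb R}\def\D{\mathbb D}
\def\fa{\mathfrak a}\def\fg{\mathfrak g}\def\fh{\mathfrak h}\def\fj{\mathfrak j}
\def\fk{\mathfrak k}\def\fl{\mathfrak l}\def\fp{\mathfrak p}\def\fs{\mathfrak s}
\def\ft{\mathfrak t}\def\fu{\mathfrak u}
\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cG{\mathcal G}\def\cI{\mathcal I}
\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cO{\mathcal O}
\def\cS{\mathcal S}\def\cT{\mathcal T}\def\cZ{\mathcal Z}
\def\bG{\mathbf G}\def\bH{\mathbf H}\def\bX{\mathbf X}
\def\oC{{}^\circ\mathcal C}\def\gl{\lambda}\def\eps{\varepsilon}
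\def\Ad{\operatorname{Ad}}\def\Re{\operatorname{Re}}\def\Op{\operatorname{Op}}
\def\git{/\!\!/}

\begin{document}

\title[Spectral synthesis for invariant distributions]
{Spectral synthesis for invariant distributions\\ on reductive symmetric and spherical spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=G/H$ be a reductive symmetric space or, more generally, a real spherical space with $H$ reductive, and let $H'$ be a second subgroup of the same kind. The relative characters are shown to be dense in the space of $H'$-invariant distributions on $X$. This determines the kernel of the invariant Fourier transform on the full Schwartz space of $X$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Every distribution on the line is a limit of finite sums of exponentials. On a real reductive group $G$, the corresponding fact is that every conjugation invariant distribution is a limit of finite sums of characters. It rests on Harish-Chandra's theory of orbital integrals, and it is the half of the invariant Paley-Wiener theorem which identifies the kernel of the trace map (see \cite{CD}, \cite{Bou}). We ask whether the same holds for the $H_2$-invariant distributions on $G/H_1$. Here $H_1$ and $H_2$ are reductive subgroups which are {\it real spherical}, that is, each has an open orbit on the real flag manifold of $G$. Symmetric subgroups are of this kind.

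The characters are now replaced by the {\it relative characters}
$$f\mapsto \eta_2(\Pi(f)\eta_1),$$
where $\Pi$ is a representation of finite length and $\eta_1$, $\eta_2$ are invariant distribution vectors. They are the local terms on the spectral side of a relative trace formula. The terms on the geometric side are invariant distributions of another nature, and one wants to know that the spectral terms determine them. Our main theorem (Thm.\ \ref{main}) says that they always do: the relative characters are dense among all invariant distributions. The theorem also allows an arbitrary system of invariant differential equations to be imposed on the distributions and on the characters.

Apart from the group, the result was known for spaces with a good theory of orbital integrals, such as $G_\C/G_\R$ \cite{Har}. Local trace formulas give spectral expansions of the regular orbital integrals in further cases, see for example \cite{BP}. This geometric route is closed in general. Already on symmetric spaces, the regular orbital integrals need not be dense among the invariant distributions (see \cite{Sek}, and \cite{RR} for $p$-adic fields). Over a $p$-adic field, the density of characters is due to Kazhdan \cite{Kaz}. That of relative characters was proved by Aizenbud, Gourevitch and Sayag \cite{AGS}, for pairs with finite multiplicities. Their proof uses that the test functions form a direct sum of finitely generated modules over the Bernstein center. As far as we know, the real case has remained open, even for $H_1=H_2$ symmetric.

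Our point of departure is the Paley-Wiener theorem of van den Ban and Schlichtkrull \cite{BS}, which extends that of Arthur \cite{Art}. It describes the $K$-finite test functions on a symmetric space as functions of the spectral parameter, subject to estimates and to the Arthur-Campoli relations. Two difficulties separate such a description from the density theorem. Firstly, in a space of holomorphic functions of several variables with growth conditions, a closed submodule need not be determined by its localizations \cite{Gur}. Hence one must know that the relations have an algebraic origin. Secondly, if a function is annihilated by the relative characters, its $K$-finite components need not be. Hence one needs estimates which are uniform in the $K$-type.

The first difficulty is met by normalizing eigenfunctions through their Taylor series along the compact orbit $K\cdot o$, rather than at infinity. The distributions of a given $K$-type supported on this orbit form a finitely generated module over the center $\cZ$ of $U(\fg)$. By a count of critical points we show that the Eisenstein integrals exhaust its dual generically (Lemma \ref{complete}). It follows that every formal eigenfunction extends to $X$, with a bound (Prop.\ \ref{cauchy}). For symmetric spaces the extension without the bound is the automatic continuity theorem of \cite{BD}, \cite{BrD}; for spherical subgroups compare \cite{AGKL}. The fundamental principle of Ehrenpreis and Palamodov can then be applied.

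The second difficulty is met by a form of the Casselman-Wallach theorem \cite{Cas}, \cite{Wal} with control of the constants on a vertical tube (Prop.\ \ref{norms}). Locally uniform versions for families are due to Bernstein and Kr\"otz \cite{BK}. For $K$-types which are not much larger than the infinitesimal character, we make Vogan's argument on lowest $K$-types \cite{Vog} quantitative. For larger $K$-types we use the microlocal operators of Nelson and Venkatesh \cite{NV}, and the fact that $G$ contracts the nilpotent cone to the origin. The resulting bounds are far from polynomial in the spectral parameter, but they can be absorbed by an approximate identity. The reduction to a tube uses the multipliers of Beuzart-Plessis, Liu, Zhang and Zhu \cite{BLZZ}.

The theorem is stated in Section 3 and reduced to a statement about wave packets in Section 4. That statement is proved in Sections 5--10. Section 11 removes the growth condition on the distributions. We do not describe the image of the invariant Fourier transform, and nonreductive subgroups, such as those of Whittaker models, are not treated.

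\section{Notation}

Let $\bG$ be a connected reductive group over $\R$ and $G=\bG(\R)$. Let $\theta$ be a Cartan involution, $K=G^\theta$ and $\fg=\fk\oplus\fp$. We identify $\fg$ with its dual by the trace form of a faithful algebraic representation, and put $|k\exp Y|=|Y|$ for $k\in K$, $Y\in\fp$. Let $\Omega$ and $\Omega_K\ge0$ be the Casimir elements of $\fg$ and $\fk$, so that $\Delta=-\Omega+2\Omega_K$ is elliptic. For an irreducible representation $\delta$ of $K$, or of its identity component $K^\circ$, we write $|\delta|^2$ for the eigenvalue of $\Omega_K$. If $V$ is a $K$-module, $V[R]$ is the sum of the isotypic components $V_\delta$ with $|\delta|\le R$.

Let $\fj^*$ be the complex dual of a Cartan subalgebra, $\fj_\R^*$ the real span of the algebraic weights, and $W$ the Weyl group. We identify $\cZ$ with $\C[\fj^*]^W$ and denote by $I_\gl$ the maximal ideal at $\gl\in\fj^*$. A $\cZ$-module, or a linear functional on one, has {\it type} $(\gl,m)$ if it is annihilated by $I_\gl^m$. We write $B(\gl,c)$ for the ball of radius $c$ in $\fj^*$, and
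$$\cT_w=\{\gl\in\fj^*\mid|\Re\gl|<w\}.$$
The average of a function $a$ over $W$ is denoted $a^\natural$.

Let $\bH\subset\bG$ be a reductive $\R$-subgroup and $H$ an open, Zariski dense subgroup of $\bH(\R)$. We assume that a minimal parabolic subgroup of $G$ has an open orbit on $X=G/H$. The variety $\bX=\bG/\bH$ is affine. After a conjugation $H$ is $\theta$-stable. Put $K_H=K\cap H$, $\fs=\fp\cap\fh^\perp$ and $o=eH$. By Mostow's decomposition $X\simeq K\times_{K_H}\fs$. In particular, $K\cdot o$ meets every component of $X$, and $\fs$ is its conormal space at $o$.

Let $l(x)=\min\{|g|\mid g\cdot o=x\}$ and $L^2_r(X)=L^2(X,e^{2rl}dx)$ for $r\in\R$. The norm of this space is denoted $\|\cdot\|_r$, and $g\in G$ acts on it with norm at most $e^{|r||g|}$. The {\it Schwartz space} $\cS(X)$ consists of the functions whose $U(\fg)$-derivatives lie in every $L^2_r(X)$. It is a quotient of $\cS(G)$, by integration over $H$. The elements of its dual are called tempered. The algebra $\D(X)$ of invariant differential operators acts continuously on $\cS(X)$.

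Let $\cE(X)$ be the $(\fg,K)$-module of $K$-finite distributions supported on $K\cdot o$. A smooth function on $X$ defines a linear functional on $\cE(X)$, which we call its {\it Cauchy data}. An analytic function, in particular a $K$-finite and $\cZ$-finite one, is determined by its Cauchy data. When we speak of the infinitesimal character of a function, we mean that of its Cauchy data.

Let $h_t\in\cS(G)$ be the kernel of $e^{-t\Delta}$. For $t>0$ and a $K$-finite tempered distribution $u$ put
$$\Theta_tu=e^{2t\Omega_K}(h_t*u).$$
This is the unique solution of moderate growth to $\partial_tv=\Omega v$, $v(0)=u$, with the $K$-types of $u$. Since $\Omega$ is central, $\Theta_t$ commutes with $\fg$, $K$ and $\D(X)$. On $\cZ$-finite elements it equals $e^{t\Omega}$.

\begin{lem}\label{dense}
For each $t>0$, the space $\Theta_t\cE(X)$ is dense in $\cS(X)$.
\end{lem}

\begin{proof}
Let $u$ be a tempered distribution which annihilates it. The same is true of each $K$-isotypic component $u_\delta$. The function $h_t*u_\delta$ is analytic \cite{Nel} and has zero Cauchy data, hence it vanishes. Then $h_{t'}*u_\delta=0$ for $t'\ge t$, and by analyticity in $t'$ for all $t'>0$. Thus $u_\delta=0$.
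\end{proof}

\section{Relative characters. Main theorem}

Let $X_1=G/H_1$ and $X_2=G/H_2$ be two spaces as in Section 2. Let $\cB$ be the space of continuous $G$-invariant bilinear forms on $\cS(X_1)\times\cS(X_2)$, with the topology of pointwise convergence. For $T\in\cB$ the distribution $T(f,\cdot\,)$ is a smooth function on $X_2$. Evaluation at $o$ identifies $\cB$ with the space of $H_2$-invariant tempered distributions on $X_1$. By the theorem of Dixmier and Malliavin, the topology of $\cB$ corresponds to the weak topology.

\begin{defi}
Let $\Pi$ be a smooth admissible Fr\'echet representation of $G$ of moderate growth and finite length, with contragredient $\Pi^\vee$. Let $\eta_1$ be a continuous $H_1$-invariant functional on $\Pi^\vee$, and $\eta_2$ a continuous $H_2$-invariant functional on $\Pi$. The element
$$J(f_1,f_2)=\Bigl\langle\int_{X_1}f_1(gH_1)\,g\eta_1\,dg,\ \int_{X_2}f_2(gH_2)\,g\eta_2\,dg\Bigr\rangle$$
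of $\cB$ is called a {\it relative character}.
\end{defi}

The two integrals lie in $\Pi$ and $\Pi^\vee$ respectively. The relative characters are $\cZ$-finite, and they form a linear space, since $\Pi$ may be a direct sum.

Let $\cI$ be an arbitrary subset of $\D(X_1)\otimes\D(X_2)$, possibly empty, and let $\cB_\cI$ be the space of $T\in\cB$ with $T\circ D=0$ for all $D\in\cI$.

\begin{theorem}\label{main}
The relative characters which belong to $\cB_\cI$ are dense in $\cB_\cI$. In particular, the relative characters are weakly dense in the space of $H_2$-invariant tempered distributions on $G/H_1$.
\end{theorem}

By the Hahn-Banach theorem the last statement has the following form.

\begin{cor}\label{kernel}
For $f\in\cS(G/H_1)$ the following are equivalent.
\begin{enumerate}
\item[\rm(i)] Every relative character vanishes on $f$.
\item[\rm(ii)] Every $H_2$-invariant tempered distribution vanishes on $f$.
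\item[\rm(iii)] The function $f$ lies in the closed span of the functions $h\cdot\phi-\phi$, where $h\in H_2$ and $\phi\in\cS(G/H_1)$.
\end{enumerate}
\end{cor}

Thus the relative characters of $f$ determine all its orbital integrals, including every invariant regularization of the singular ones.

\begin{rem}
The theorem extends to distributions which transform by finite order characters of $H_1$ and $H_2$. One replaces the groups by the kernels of the characters, and averages over the finite quotients. Hence it applies to every pair of symmetric subgroups, and to both sides of the Jacquet-Rallis trace formula at the archimedean places.
\end{rem}

\section{Multipliers and wave packets}

Each $\theta$-stable real Cartan subalgebra, with an identification of its complex dual with $\fj^*$, defines a rational involution $\vartheta$ of $\fj^*_\R$, equal to $+1$ on the compact part. These involutions lie in one coset of $W$. Put $\Xi_\vartheta=\{\gl\mid\bar\gl=\vartheta\gl\}$. The infinitesimal character $\chi$ of an irreducible tempered representation lies in some $\Xi_\vartheta$, and $\Re\chi$ lies in a fixed $W$-stable rational lattice $\Lambda$. We choose $\Lambda$ to contain the algebraic weights.

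Let $\Xi$ be the union of $i\fj_\R^*$ and the $\Xi_\vartheta$. Let $\cM$ be the algebra of $W$-invariant entire functions which have polynomial growth on $\Xi+B(0,c)$ for every $c$. By the multiplier theorem of \cite[\S2]{BLZZ}, each $\mu\in\cM$ defines a continuous operator $f\mapsto\mu f$ on $\cS(G)$ such that
\begin{equation}\label{mult}
\pi(\mu f)=\mu(\chi_\pi)\pi(f)
\end{equation}
for every irreducible admissible $\pi$, with infinitesimal character $\chi_\pi$. Since $\phi*\mu f=\mu\phi*f$, the operator descends to $\cS(X)$, where it commutes with $G$ and $\D(X)$. We need an estimate, which is obtained by the method of \cite{BLZZ}.

\begin{lem}\label{multest}
Let $\mathsf s$ be a continuous seminorm on $\cS(X)$. There exist $c>0$, $m_0\in\mathbb N$ and a continuous seminorm $\mathsf s'$ such that
\begin{equation}\label{multineq}
\mathsf s(\mu f)\le\mathsf s'(f)\,\sup_\chi\sup_{\gl\in B(\chi,c)}(1+|\gl|)^{-1}|\mu(\gl)|
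\end{equation}
for $\mu\in\cM$. Here $\chi$ runs over the tempered infinitesimal characters. One may omit those $\chi$ for which $\mu$ vanishes to order $m_0$ on $(\chi+\Lambda)\cap B(\chi,c)$.
\end{lem}

\begin{proof}
It suffices to treat the norms $\|\cdot\|_r$ on $\cS(G)$. Choose an algebraic representation $(\rho,E)$ with $\|\rho(g)\|_{\rm HS}\ge e^{r|g|}$. The Plancherel formula for $G$ gives
$$\|\mu f\|_r^2\le\int\|(\pi\otimes\rho)(\mu f)\|_{\rm HS}^2\,d\pi.$$
If $\pi$ is a generic minimal principal series, then $\pi\otimes\rho$ is a direct sum of irreducible ones. By (\ref{mult}), $\mu$ acts on it through the functional calculus of $\cZ$. This persists for all principal series by continuity, and hence for all irreducible $\pi$.

Let $\chi=\chi_\pi$. The product $I$ of the ideals $I_{\chi+\nu}$, over the weights $\nu$ of $E$ with multiplicity, annihilates $\pi\otimes\rho$ (cf.\ \cite{Kos2}). Indeed, it annihilates the tensor product of $E$ with a Verma module, and the annihilator of the latter is $U(\fg)I_\chi$. Hence $\mu$ acts by zero if it vanishes to order $m_0=|W|\dim E$ at the points $\chi+\nu$.

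In linear coordinates $\gl_i$, the ideal $I\C[\fj^*]$ contains the polynomials
$$b_i(\gl_i)=\prod_\nu\prod_{s\in W}\bigl(\gl_i-(s(\chi+\nu))_i\bigr).$$
Let $U_i\subset\C$ be the union of the unit discs around the roots of $b_i$. Consider the function which equals $\mu$ on the components of $\prod U_i$ that contain a point $s(\chi+\nu)$, and is zero on the other components. Interpolate it modulo the $b_i$ by Hermite's integral formula, and average over $W$. We obtain $z\in\cZ$ of bounded degree which acts on $\pi\otimes\rho$ as $\mu$ does. Its coefficients are at most $C(1+|\chi|)^N\sup_{B(\chi,c)}|\mu|$. Finally, for fixed $z'\in\cZ$ the integral
$$\int(1+|\chi_\pi|)^{2N+2}\|(\pi\otimes\rho)(z'f)\|^2_{\rm HS}\,d\pi$$
is the square of a continuous seminorm of $f$.
\end{proof}

\begin{defi}\label{carried}
A form $T\in\cB_\cI$ is {\it carried by} $\cT_w$ if there is a linear map $a\mapsto T_a$, from the $W$-invariant holomorphic functions of polynomial growth on $\cT_{w+1}$ to $\cB_\cI$, with the following properties.
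\begin{enumerate}
\item[(i)] $T_1=T$, and $T_{za}(f_1,f_2)=T_a(zf_1,f_2)$ for $z\in\cZ$.
\item[(ii)] For every $k$ there are continuous seminorms $\mathsf s_1,\mathsf s_2$ such that
$$|T_a(f_1,f_2)|\le\mathsf s_1(f_1)\mathsf s_2(f_2)\sup_{\gl\in\cT_w}(1+|\gl|)^{-k}|a(\gl)|.$$
\end{enumerate}
\end{defi}

Fix a finite $W$-stable set $\cL$ of real linear forms on $\fj^*$, integral on $\Lambda$. We require that $\cL$ spans the dual of $\fj^*$, and that for each $\vartheta$ it contains a basis of the forms which vanish on the $-1$ eigenspace of $\vartheta$.

\begin{lem}\label{tube}
The forms carried by some tube are dense in $\cB_\cI$.
\end{lem}

\begin{proof}
Choose real homogeneous generators of $\C[\fj^*]^W$ which are eigenvectors of $\vartheta$. On each of the subspaces that make up $\Xi$, each generator is real or purely imaginary. Hence a sum of suitable powers of them is a homogeneous invariant $\kappa$, of degree at least $4$, which is positive on $\Xi\setminus\{0\}$. On $\Xi+B(0,c)$ we have $\Re\kappa\ge c'|\gl|^4-C$.

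Let $T\in\cB_\cI$, with $|T(f_1,f_2)|\le\mathsf s(f_1)\mathsf s_2(f_2)$, and let $m_0$ be given by Lemma \ref{multest}. Put
$$\psi_n(\gl)=\prod_{\ell\in\cL}\prod_{k>n}\bigl(1-\ell(\gl)^2/k^2\bigr)^{m_0},\qquad\mu=\psi_ne^{-\eps\kappa}.$$
Then $|\psi_n(\gl)|\le e^{C|\gl|^2/n}$, and $\psi_n\to1$ locally uniformly. Hence $\mu\in\cM$. By (\ref{multineq}), the form $T(\mu f_1,f_2)$ tends to $T$ when first $n\to\infty$ and then $\eps\to0$.

If $\chi$ is tempered and $|\Re\chi|$ is large, then some $\ell\in\cL$ takes integer values of modulus $>n$ on $(\chi+\Lambda)\cap B(\chi,c)$. Such $\chi$ may be omitted in (\ref{multineq}) for the multiplier $a\mu$, $a\in\cM$. Since $\mu$ decreases rapidly on tubes, the forms $T(a\mu f_1,f_2)$ satisfy (i) and (ii) of Definition \ref{carried}, for some $w$ and all $a\in\cM$.

They extend by continuity to the functions $a$ of the definition. Indeed, such a function is approximated on $\cT_w$, in a norm as in (ii), by its convolutions with Gaussians along $i\fj^*_\R$. These are entire of order at most two, and they belong to $\cM$ after multiplication by $e^{-\eps'\kappa}$.
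\end{proof}

Given $w$, fix $\alpha>0$ such that $\alpha|\Re\ell|\le1$ on $\cT_{w+3}$ for $\ell\in\cL$, and put
$$\omega_t(\gl)=\exp\Bigl(-t\sum_{\ell\in\cL}\cos(\alpha\ell(\gl))\Bigr),\qquad t>0.$$
Since $\Re\cos(x+iy)=\cos x\cosh y$, there are $c,\eps>0$ such that
\begin{equation}\label{outer}
|\omega_t(\gl)|\le\exp(-cte^{2\eps|\gl|}),\qquad\gl\in\cT_{w+3}.
\end{equation}

By a {\it wave packet} in $\cB_\cI$ we mean a form $\int J_y\,d\nu(y)$. Here $\nu$ is a finite complex measure, $y\mapsto J_y$ is a measurable family of relative characters in $\cB_\cI$, and the integral converges absolutely on each pair $(f_1,f_2)$. The main step in the proof of Theorem \ref{main} is the following.

\begin{theorem}\label{packet}
Let $T\in\cB_\cI$ be carried by $\cT_w$, and let $a_t=\omega_te^{2t\Omega}$. Then $T_{a_t}$ is a wave packet in $\cB_\cI$ for every $t>0$.
\end{theorem}

It is proved in Section 10. Theorem \ref{main} follows at once. A wave packet lies in the closure of the relative characters in $\cB_\cI$. As $t\to0$, the functions $a_t$ tend to $1$ on $\cT_w$, boundedly and locally uniformly. Hence $T_{a_t}\to T$, and we conclude by Lemma \ref{tube}.

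\section{The fundamental principle on convex sets}

Let $\Gamma$ be a $p\times q$ matrix over $\C[\fj^*]$. By the theorem of Ehrenpreis and Palamodov there are finitely many pairs $(V_j,\cN_j)$ with the following properties. Each $V_j$ is the variety of an associated prime of the cokernel of $\Gamma$. Each $\cN_j$ is a row of $p$ differential operators with polynomial coefficients. A holomorphic germ $a\in\cO^p$ lies in $\Gamma\cO^q$ if and only if $\cN_ja$ vanishes on $V_j$ for all $j$. The $\cN_j$ are called {\it Noetherian operators}.

\begin{lem}\label{EP}
There exist $C$ and $N$ with the following property. Let $U\subset\fj^*$ be open and convex, let $U'=U+B(0,1)$, and let $a\in\cO(U')^p$. Then there is $c\in\cO(U)^q$ such that
$$\sup_U\,(1+|\gl|)^{-N}|a-\Gamma c|\le C\max_j\sup_{V_j\cap U'}|\cN_ja|.$$
If $a$ has polynomial growth, $c$ can be chosen with polynomial growth.
\end{lem}

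\begin{proof}
For small balls of fixed radius and arbitrary center this is the semilocal theorem of \cite[Ch.\ III]{Ehr}; see also \cite{Pal} and \cite[\S\S7.6, 7.7]{Hor}. The same theorem solves $\Gamma c=b$ on a smaller ball, with $|c|\le C(1+|\gl|)^N\sup|b|$, whenever the equation is solvable.

The passage to $U$ is the usual one, as in \cite[\S7.6]{Hor}. Cover by such balls and extend $\Gamma$ to a finite free resolution. The differences of the local representatives $a-\Gamma c$ form a cocycle. It is lifted along the resolution with polynomial bounds. One then returns along the resolution by solving coboundary equations in free modules. These are solved with polynomial bounds by H\"ormander's $L^2$ estimate for $\bar\partial$, which holds on every convex open set. Each of the finitely many steps shrinks the set by a small fixed amount. The same argument, applied to the local solutions of $\Gamma c=b$, gives the last statement.
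\end{proof}

We shall use this for a finitely generated $\cZ$-module $\cG$, with $\Gamma$ a matrix of relations among generators $x_1,\dots,x_p$. For $x=\sum z_ix_i\in\cG$ and a holomorphic function $a$, we write $\cN_j(ax)$ for the restriction of $\cN_j(az_1,\dots,az_p)$ to $V_j$. It does not depend on the choice of the $z_i$. For $\gl\in V_j$, the functional $x\mapsto\cN_j(ax)(\gl)$ has type $(\gl,m)$, where $m$ exceeds the order of $\cN_j$. Since $\C[\fj^*]$ is finite and free over $\cZ$, each $V_j$ is a component of the preimage of an associated variety of $\cG$.

\section{Eisenstein integrals}

In this section and the next we consider one space $X=G/H$. Let $P=MAN$ be a minimal parabolic subgroup with $\fa\subset\fp$. Let $\bX^0\subset\bX$ be the open orbit of its complexification. The preimage $X^0\subset X$ is a finite union of open $P$-orbits $O$. Each of them meets $K\cdot o$, because $G=PK$.

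Let $\fa_X\subset\fa$ be the annihilator of the Lie algebra of the stabilizer $P_y$, $y\in X^0$, and let $n=\dim\fa_X$. Since $\bX$ is affine, there are real regular functions $\phi_1,\dots,\phi_n$, semi-invariant under $P$, each with zero set $\bX\setminus\bX^0$, whose weights form a basis of $\fa_X$. In the corresponding coordinates on $\fa_{X\C}$ we put $|\phi|^\gl=\prod|\phi_i|^{\gl_i}$, so that $|\phi|^\gl(ax)=a^\gl|\phi|^\gl(x)$ for $a\in A$.

Let $L$ be the centralizer of $\fa_X$, and let $Q=LU$ be the parabolic subgroup generated by $L$ and $P$. Let $L_{\rm n}$ be the subgroup generated by the unipotent elements of $L$. We recall from the local structure theorem \cite{KKS} that the $\phi_i$ are semi-invariant under $Q$, that each $O$ is a $Q$-orbit, and that the image of $Q_y$ in $L$ contains $L_{\rm n}$ for $y\in X^0$.

For $y\in\bX^0$ let $\Phi(y,\gl)=\sum\gl_i\,d\log\phi_i(y)\in\fh_{y\C}^\perp$, where $\fh_y$ is the stabilizer of $y$ in $\fg$. This is the only element of $\fh_{y\C}^\perp$ which agrees with $\gl$ on the Lie algebra of $P$. It is equivariant under $Q$. Hence its class in $T^*\bX\git\bG=\fh_\C^\perp\git\bH$ is independent of $y$. We denote this class by $\varpi(\gl)$. Its image in $\fg_\C\git\bG=\fj^*/W$ is that of $\gl$. Therefore $\varpi$ is a finite map, and its image $Y$ is closed.

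We fix a generic real $\gl_0$ with positive coordinates; in particular, the centralizer of $\gl_0$ is $L$. On $O\cap K\cdot o$ the function $|\phi|^{\gl_0}$ attains a maximum, at a point $y_O=k_O\cdot o$. There $\Phi(y_O,\gl_0)$ vanishes on $\fk$, and so it equals $\gl_0$. Thus
$$\xi_O=\Ad(k_O)^{-1}\gl_0$$
belongs to $\fs$ and has class $\varpi(\gl_0)$.

\begin{lem}\label{critical}
The quotient $\fs_\C\git K_{H\C}$ maps onto $Y$ by a finite map. Every closed $K_{H\C}$-orbit in $\fs_\C$ with class $\varpi(\gl_0)$ contains one of the points $\xi_O$.
\end{lem}

\begin{proof}
Let $\xi\in\fs$ be close to $\xi_O$. Write $\xi=\Ad(k)^{-1}\gl$, with $\gl$ in a closed chamber of $\fa$ that contains $\gl_0$. Then $k$ is close to $(K\cap L)k_O$, so that $y=k\cdot o\in X^0$. Since $\gl\in\fh_y^\perp$, we have $\gl\in\fa_X$ and $\gl=\Phi(y,\gl)$. Thus an open subset of $\fs$ maps into $Y$, and hence so does $\fs_\C$.

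We use the theorem of Kempf and Ness \cite{KN}, for the compact form $\fk+i\fp$. Let $\xi^*$ be the adjoint of $\xi$; on $\fp_\C$ this is complex conjugation. A closed $K_{H\C}$-orbit in $\fs_\C$ contains a vector $\xi$ of minimal length. For this vector $[\xi,\xi^*]$ is orthogonal to $\fk\cap\fh$. Since $[\xi,\xi^*]\in\fk_\C$, it is then orthogonal to all of $\fh$. Hence $\xi$ is also minimal for $\bH$. If its class is zero, then $\xi=0$. By homogeneity the map $\fs_\C\git K_{H\C}\to Y$ is therefore finite. It is surjective because the possible $\gl_0$ are Zariski dense.

Now assume that $\xi$ has class $\varpi(\gl_0)$. The vector $\xi_O$ is minimal as well. Hence $\xi=\Ad(u)\xi_O$ with $u$ in the compact form of $\bH$. It follows that $\xi^*=\xi$, that is, $\xi\in\fs$. Elements of $\fp$ which are conjugate under $\bG$ are conjugate under $K$. Thus $\xi=\Ad(k)^{-1}\gl_0$ with $k\in K$. The element $kuk_O^{-1}$ centralizes $\gl_0$, and so it preserves $\bX^0$. Consequently $k\cdot o$ lies in an open orbit $O'$, and $\Phi(k\cdot o,\gl_0)=\gl_0$.

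Write $k=pk_{O'}h^{-1}$ with $p\in P$, $h\in H$. The equivariance of $\Phi$ gives $\Ad(p)\gl_0=\gl_0$. Hence $\xi=\Ad(h)\xi_{O'}$. Write $h=k'\exp Z$ with $k'\in K_H$, $Z\in\fh\cap\fp$. Since $e^{\operatorname{ad}Z}\xi_{O'}\in\fp$, application of $\theta$ shows that $[Z,\xi_{O'}]=0$. Hence $\xi=\Ad(k')\xi_{O'}$.
\end{proof}

Fix $R$, and let $\tau$ be the right regular representation of $K$ on $V_\tau=C(K)[R]$. By $u\mapsto(x\mapsto u(\,\cdot\,x))$, the space $C^\infty(X)[R]$ is identified with the space of $\tau$-spherical functions $X\to V_\tau$. Let $\oC$ be the space of functions $\psi\colon X^0\to V_\tau$ which are equivariant under $K\cap L$ and invariant under $L_{\rm n}AU$. We claim that
\begin{equation}\label{dimC}
\dim\oC=\sum_O\dim V_\tau^{K_O},
\end{equation}
where $K_O$ is the stabilizer of $\xi_O$ in $K_H$. Let $y=y_O$. The group $Q_y$ fixes $\Phi(y,\gl_0)=\gl_0$. Hence $Q_y=L\cap H_y$, and it contains $L_{\rm n}$. The value $\psi(y)$ can be any vector fixed by $K\cap L\cap AQ_y$. Since $H_y$ is stable under polar decomposition, this group is $K\cap L\cap H_y=k_OK_Ok_O^{-1}$. This proves (\ref{dimC}).

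For $\psi\in\oC$ and $\Re\gl_i$ large we extend $\psi|\phi|^\gl$ by zero to $X$, and define the {\it Eisenstein integral}
$$E(\psi:\gl:x)=\int_K\tau(k)^{-1}(\psi|\phi|^\gl)(kx)\,dk.$$

\begin{lem}\label{eis}
The Eisenstein integral is meromorphic in $\gl\in\fa_{X\C}$, and it is injective in $\psi$ for generic $\gl$. For each $w$ there are a polynomial $b\ne0$ and $r>0$ such that, for every $u\in U(\fg)$ and suitable $C$, $N$,
$$|b(\gl)\,uE(\psi:\gl:x)|\le C(1+|\gl|)^Ne^{rl(x)},\qquad|\Re\gl|<w.$$
\end{lem}

\begin{proof}
The function $\psi$ is bounded and semialgebraic. By resolution of singularities \cite{Ati}, the distribution $k\mapsto(\psi|\phi|^\gl)(k\cdot o)$ on $K$ is a finite sum of direct images of products of powers of coordinates. By partial integration it is meromorphic in $\gl$. On a tube, after multiplication by a polynomial, it has bounded order and polynomial growth. A change of variables by the Iwasawa decomposition expresses $E(\psi:\gl:gH)$ as its value on a translate by $g^{-1}$ of a $K$-finite vector in the principal series. On the tube, such a translate has $C^k$-norm at most $C(1+|\gl|)^ke^{r|g|}$. Application of $u$ replaces the $K$-finite vector by another one, polynomial in $\gl$. This gives the estimate.

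By Frobenius reciprocity, $\psi$ is a sum of tensors, each formed from a $K$-finite vector and an $H$-invariant functional of a representation induced from $Q$. The inducing data are $\gl$ and finitely many irreducible representations of the compact group $L/L_{\rm n}A$. For generic $\gl$ these induced representations are irreducible and mutually inequivalent, by Bruhat's theorem (see \cite[\S1.2]{KS}). Hence the corresponding sum of matrix coefficients vanishes only for $\psi=0$.
\end{proof}

There is a basis $\psi_i$ of $\oC$ such that $E(\psi_i:\gl)$ has infinitesimal character $\Lambda_i+\gl$, with $\Lambda_i\in\fj^*_\R$. All $\Lambda_i$ have the same component along $\fa$. From now on we translate the parameter $\gl$ so that $\Lambda_i\perp\fa_X$.

\begin{lem}\label{complete}
The $\cZ$-module $\cE(X)[R]$ is finitely generated. Each of its associated varieties is the image of some $\Lambda_i+\fa_{X\C}$. Let $\chi$ be a generic point of such a variety. Then every functional of type $(\chi,m)$ on $\cE(X)[R]$ is the Cauchy data of a linear combination of $\gl$-derivatives, of order $<m$, of Eisenstein integrals with infinitesimal character $\chi$.
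\end{lem}

\begin{proof}
Choose $z_1,\dots,z_n\in\cZ$ whose leading terms have no common zero on $\fa_{X\C}\setminus\{0\}$. Let $\cZ_0=\C[z_1,\dots,z_n]$, and let $d$ be the product of the degrees. Let $W_X$ be the group of linear maps $s$ of $\fa_X$, induced by elements of $W$, for which $\varpi\circ s=\varpi$. The generic fibers of $\varpi$ are the orbits of $W_X$. Hence the leading terms of the $z_k$ define a finite map $Y\to\C^n$ of degree $d/|W_X|$.

Filter $\cE=\cE(X)[R]$ by the order transversal to $K\cdot o$. Then
$$\operatorname{gr}\cE=(\C[\fs]\otimes V_\tau^*)^{K_H},$$
and $\cZ$ acts on it through the restrictions of the symbols to $\fs$. By Lemma \ref{critical} this module is finitely generated and torsion free over $\operatorname{gr}\cZ_0$. Hence $\cE$ has the same properties over $\cZ_0$, and it has the same rank.

The real points of $\fs_\C$ have closed orbits, so the generic fiber of $\fs_\C\to\fs_\C\git K_{H\C}$ is a single closed orbit. The fiber of $\operatorname{gr}\cE$ at its image has the dimension of the space of vectors in $V_\tau$ fixed by the stabilizer. Therefore, by Lemma \ref{critical} and (\ref{dimC}),
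\begin{equation}\label{rank}
\operatorname{rank}_{\cZ_0}\cE\le d\,\dim\oC/|W_X|.
\end{equation}

We now construct as many independent eigenfunctions. Let $t\in\C^n$ be generic. For each $i$ the equations $z_k(\Lambda_i+\gl)=t_k$ have $d$ solutions $\gl$. For given $\gl$, let $F_\gl$ be the span of those $E(\psi_i:\gl)$ for which $\gl$ is a solution. By Lemma \ref{eis}, $\sum_\gl\dim F_\gl=d\dim\oC$.

For $D\in\D(X)$ we have $D(\psi|\phi|^\gl)=(D_\gl\psi)|\phi|^\gl$, with $D_\gl\in\operatorname{End}(\oC)$ polynomial in $\gl$. The leading term of $D_\gl$ is the scalar obtained by evaluating the symbol of $D$ at $\varpi(\gl)$. By symmetrization, every homogeneous element of $\C[\fh^\perp]^H$ is such a symbol. In particular, each $F_\gl$ is a $\D(X)$-module.

Suppose that $F_\gl$ and $F_{\gl'}$ have a common composition factor. Then $\Lambda_{i'}+\gl'=s(\Lambda_i+\gl)$ for some $i,i'$ and $s\in W$. Since $t$ is generic, $s$ preserves $\fa_X$ and $\gl'=s\gl$. If $s$ did not induce an element of $W_X$, there would be a $D$ for which $D_\gl$ and $D_{s\gl}$ have different leading terms, and hence generically no common eigenvalue. So $\gl'\in W_X\gl$.

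In each $W_X$-orbit choose a point $\gl$ with $\dim F_\gl$ maximal. The sum of the chosen spaces is direct, and its dimension is at least $d\dim\oC/|W_X|$. By (\ref{rank}), its Cauchy data fill the dual of the fiber of $\cE$ at $t$.

Since $\cE$ is torsion free, each associated variety dominates $\C^n$. Over a generic $t$, the support consists of characters of Eisenstein integrals. This proves the second statement. Near a generic $t$ the module $\cE$ is free, and the solutions $\gl$ are local coordinates. The Eisenstein integrals provide a holomorphic frame for the dual bundle. Hence their derivatives of order $<m$ span the functionals annihilated by the $m$-th power of the maximal ideal of $t$. The last statement follows by taking the component at $\chi$.
\end{proof}

\section{The Cauchy problem along the compact orbit}

\begin{prop}\label{cauchy}
Let $R,w,m$ and $\eps>0$ be given. There exist $r,C>0$ and a finite set $S\subset\cE(X)[R]$ with the following property. Let $\varphi$ be a functional of type $(\gl,m)$ on $\cE(X)[R]$, with $\gl\in\cT_w$. Then $\varphi$ is the Cauchy data of a unique $\cZ$-finite function $u\in C^\infty(X)[R]$, and
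$$\|u\|_{-r}\le\exp(Ce^{\eps|\gl|})\max_{e\in S}|\varphi(e)|.$$
\end{prop}

We first prove a lemma on division. Let $V\subset\fj^*$ be the complexification of an affine subspace of $\fj^*_\R$.

\begin{lem}\label{nev}
Let $u$ be a holomorphic function on $V\cap\cT_{w'}$, $w'\ge8$, with values in a Banach space. Assume that $hu$ is bounded, for a bounded holomorphic scalar function $h\not\equiv0$. Then $\|u(\gl)\|\le\exp(Ce^{c|\gl|/w'})$ on $V\cap\cT_{w'/2}$, where $c$ depends only on $\dim V$.
\end{lem}

\begin{proof}
We may assume $|h|\le1$. Let $v(\gl)$ be the integral of $-\log|h|$ over the ball of radius $w'/8$ in $V$ with center $\gl$. The means of the nonnegative superharmonic function $-\log|h|$ decrease with the radius. Hence $v(\gl')\le4^{\dim V}v(\gl)$ if $|\gl-\gl'|\le w'/8$. It follows that $v(\gl)\le Ce^{c|\gl|/w'}$. Since $\log\|u\|$ is subharmonic and at most $C-\log|h|$, we obtain $\log\|u(\gl)\|\le C(1+v(\gl))$.
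\end{proof}

\begin{proof}[Proof of Proposition \ref{cauchy}]
Let $e_1,\dots,e_p$ generate $\cE=\cE(X)[R]$, and let $(V_j,\cN_j)$ be Noetherian operators. By Lemma \ref{complete}, each $V_j$ is a $W$-conjugate of some $\Lambda_i+\fa_{X\C}$. We begin with the functionals $\cN_{j,\chi}\colon e\mapsto\cN_j(e)(\chi)$, which are polynomial in $\chi\in V_j$.

By Lemma \ref{complete}, for generic $\chi$ the functional $\cN_{j,\chi}$ is the Cauchy data of a combination
$$u_j(\chi)=\sum_kc_k(\chi)E_k(\chi).$$
Here each $E_k(\chi)$ is a $\gl$-derivative of an Eisenstein integral, evaluated at a real affine function of $\chi$. We take the $E_k$ generically independent. By Cramer's rule, the $c_k$ are rational functions of $\chi$ and of finitely many Cauchy data of the $E_k$.

Polynomial growth on a tube is removed by a Gaussian factor. Hence Lemma \ref{eis} shows that for each $w'$ there are $r$ and a bounded holomorphic $h\not\equiv0$ on $V_j\cap\cT_{w'}$, such that $hu_j$ is holomorphic and bounded there, with values in $L^2_{-r}(X)$. The family $u_j$ has no poles. Indeed, at a generic point of a polar hypersurface, the leading Laurent coefficient would be a nonzero $K$-finite and $\cZ$-finite function with zero Cauchy data. We take $w'$ large in Lemma \ref{nev} and obtain, for a suitable $r$,
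\begin{equation}\label{uj}
\|u_j(\chi)\|_{-r}\le\exp(Ce^{\eps|\chi|}),\qquad\chi\in V_j\cap\cT_{w+3}.
\end{equation}

Now let $\varphi$ be given, and let $e\in\cE$. By Lemma \ref{EP}, we have $e=\sum b_ie_i$ in $\cO(B(\gl,1))\otimes_\cZ\cE$, with
$$|b_i|\le C(1+|\gl|)^N\max_j\sup_{V_j\cap B(\gl,2)}|\cN_j(e)|.$$
Let $c=1/(2|W|)$, and let $U\subset B(\gl,1)$ be the component of $\bigcup_sB(s\gl,c)$ which contains $\gl$. Each $s\in W$ either preserves $U$ or moves it off itself. After averaging over the stabilizer, we may assume that the $b_i$ are functions on the image of $U$ in $\fj^*/W$. By the \L ojasiewicz inequality this image contains a polydisc of radius $c'(1+|\gl|)^{-N'}$ around the image of $\gl$, in the coordinates given by generators of $\cZ$.

In the computation of $\varphi(e)$, each $b_i$ may be replaced by its Taylor polynomial of degree $<m$ in these coordinates. Let $S$ consist of the products of the $e_i$ with the monomials of degree $<m$. By Cauchy's estimates, with a new $N$,
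$$|\varphi(e)|\le C(1+|\gl|)^N\max_S|\varphi|\ \max_j\sup_{V_j\cap B(\gl,2)}|\cN_j(e)|.$$
By the theorems of Hahn-Banach and Riesz, $\varphi=\sum_j\int\cN_{j,\chi}\,d\nu_j(\chi)$. The $\nu_j$ are measures on $V_j\cap\overline{B(\gl,2)}$ of total variation at most $C(1+|\gl|)^N\max_S|\varphi|$.

Put $u=\sum_j\int u_j(\chi)\,d\nu_j(\chi)$. Its Cauchy data are $\varphi$, and the estimate follows from (\ref{uj}). The isotypic components of the $u_j(\chi)$ are annihilated by a fixed power of $\Delta-c$, with $c$ in a compact set. Hence these functions are locally uniformly analytic, and $u$ is analytic. It follows that $u$ is $\cZ$-finite, since its Cauchy data are.
\end{proof}

\section{Lowering of $K$-types}

This section and the first half of the next concern only $G$. By a {\it norm of growth $r$} on a Harish-Chandra module $V$ we mean a $K$-invariant Hermitian norm $p$, whose completion carries a representation $\pi$ of $G$ with underlying module $V$ and $\|\pi(g)\|\le e^{r|g|}$. If $V$ has type $(\gl,m)$ and $u\in U(\fg)$ has order $k$, then
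\begin{equation}\label{elliptic}
p(uv)\le C(1+R+|\gl|)^kp(v),\qquad v\in V[R],
\end{equation}
where $C$ depends only on $u$, $r$ and $m$. Indeed, for $v\in V_\delta$ the matrix coefficients of $v$ are annihilated by $(\Delta-c)^m$, with $|c|\le C(1+|\delta|+|\gl|)^2$. We apply interior elliptic estimates on a ball of radius $(1+|\delta|+|\gl|)^{-1}$ in $G$. The case of $V[R]$ follows by orthogonality, since $u$ shifts highest weights by bounded amounts.

For two such norms $p,q$ we put
$$A(R)=\sup\{q(v)\mid v\in V[R],\ p(v)\le1\}.$$

\begin{lem}\label{lower}
For each $w$ there exists $R_0\ge1$ with the following properties.
\begin{enumerate}
\item[\rm(i)] For each $R$ there is $z\in\cZ$, with $|z|\ge1$ on $\cT_w$, such that $zV[R]\subset U(\fg)V[R_0]$ for every $(\fg,K)$-module $V$.
\item[\rm(ii)] Given $r$ and $m$, there is $C$ such that
$$A(R)\le\exp\bigl(C(1+R+|\gl|)^3\bigr)A(R_0)$$
for every Harish-Chandra module of type $(\gl,m)$ with $\gl\in\cT_w$, and any two norms of growth $r$ on it.
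\end{enumerate}
\end{lem}

\begin{proof}
We follow the use of Lie algebra cohomology in \cite{Vog}, keeping track of the homotopies. Let $\ft\subset\fk$ be a maximal torus, with a positive system for $\fk$ and half sum $\rho_c$. Let $v\in V$ be a highest weight vector for a $K^\circ$-type $\delta$, of weight $\mu$, with $|\mu|$ large.

{\it Choice of a parabolic subalgebra.} Let $E$ be a large constant. There is a decomposition $\mu=\mu'+\mu''$ and a number $\gamma\ge1$, bounded in terms of $E$, such that $|\mu''|\le\gamma$ and
$$\langle\beta,\mu'\rangle=0\quad\text{or}\quad|\langle\beta,\mu'\rangle|\ge E\gamma$$
for every weight $\beta$ of $\ft$ in $\fg_\C$. To see this, start with $\mu'=\mu$ and $\gamma=1$. As long as some $\beta$ violates the condition, project $\mu'$ orthogonally to $\beta$ and to the weights used before, and increase $\gamma$. This ends after at most $\dim\ft$ steps.

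Let $\fl+\fu$ be the $\theta$-stable parabolic subalgebra defined by $\mu'$, and write $\fu=\fu_k\oplus\fu_p$. For $E$ large, $\mu'$ is dominant for $\fk$, and $\fu_k$ is a sum of positive root spaces. There are finitely many possibilities for $\fu$. For each of them we fix a basis of the space of elements of $i\ft$ which are central in $\fl$, consisting of elements that are positive on the weights of $\fu$. One basis element $Y$ satisfies $|\mu(Y)|\ge c|\mu|$.

{\it The first homotopy.} The complex $\Lambda^\bullet\fu^*\otimes U(\fg)$ consists of free right $U(\fg)$-modules, and it has cohomology only in the top degree. By the lemma of Casselman and Osborne \cite{CO}, this cohomology is annihilated by $b(Y)$, where
$$b(x)=\prod_{s\in W}\bigl(x+c_0-(s\gl)(Y)\bigr)\in\cZ[x]$$
with $c_0$ a real constant. Hence $b(Y)=dh+hd$, for a fixed $\ft$-equivariant matrix $h$ over $U(\fg)$. The same identity then holds on $\Lambda^\bullet\fu^*\otimes V$.

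Let $n_p=\dim\fu_p$, and let $\omega$ span $\Lambda^{n_p}\fu_p^*$. Since $\fu_kv=0$, the cochain $\omega\otimes v$ is closed. Its weight $\nu$ is within a bounded distance of $\mu$. Put $z_\delta=b(\nu(Y))\in\cZ$ and $y=h(\omega\otimes v)$. Then
\begin{equation}\label{cobound}
dy=\omega\otimes z_\delta v,
\end{equation}
and $|z_\delta|\ge1$ on $\cT_w$ if $|\mu|$ is large.

{\it The second homotopy.} Write the complex as $\Lambda^\bullet\fu_p^*\otimes\Lambda^\bullet\fu_k^*\otimes V$. Grade the first factor lexicographically, by exterior degree and then by the eigenvalue of $Y$. Then $d=d_0+d'$, where $d_0$ is the differential of $\Lambda^\bullet\fu_k^*\otimes V$ and $d'$ raises the grade. Below we apply $d$ a bounded number of times, together with operators that preserve the $K^\circ$-types of $V$. Hence only types whose highest weight $\mu_1$ satisfies $|\mu_1-\mu|\le C$ occur, with $C$ independent of $E$.

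By Kostant's theorem \cite{Kos1}, the eigenvalues of $Y$ on the $\fu_k$-cohomology of positive degree of such a type are of the form $(s(\mu_1+\rho_c)-\rho_c)(Y)$. Here $s$ belongs to the Weyl group of $\fk$, and $sY\ne Y$. Since $\mu'-cE\gamma Y$ is dominant for a fixed $c>0$, we have $(\mu'-s\mu')(Y)\ge c'E\gamma$. So for $E$ large this cohomology does not occur in the cochains of weight $\nu$.

The eigenvalues of Kostant's Laplacian $\Box=d_0d_0^*+d_0^*d_0$ are differences of squared lengths of weights, up to a fixed factor. Thus the nonzero ones are bounded below. Therefore $h_0=d_0^*\Box^{-1}$ contracts $d_0$ in positive degree on the cochains under consideration. It is bounded by a fixed constant in every $K$-invariant Hermitian norm.

Suppose that the component $y_0$ of $y$ of lowest grade has positive degree in $\fu_k^*$. By (\ref{cobound}), $d_0y_0=0$. Replacing $y$ by $y-dh_0y_0$ preserves (\ref{cobound}) and raises the lowest grade. After a bounded number of steps, $y$ lies in $\Lambda^{n_p-1}\fu_p^*\otimes V$. Write $y=\sum_\beta\iota(e_\beta)\omega\otimes v_\beta$, where $e_\beta$ runs over a weight basis of $\fu_p$ and $v_\beta$ has weight $\mu-\beta$. Then (\ref{cobound}) says that $y$ is $\fu_k$-invariant and that
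\begin{equation}\label{step}
z_\delta v=\sum_\beta e_\beta v_\beta.
\end{equation}

{\it Conclusion.} Consider the components of the $v_\beta$ in a type $\mu_1$. Among the nonzero ones, take one with maximal eigenvalue of $Y$. It is annihilated by $\fu_k$. Hence $\mu_1-(\mu-\beta)$ is orthogonal to $\mu'$, for the corresponding $\beta$. Consequently
$$|\mu_1+\rho_c|^2-|\mu+\rho_c|^2\le-2\langle\beta,\mu'\rangle+C\gamma\le-2E\gamma+C\gamma\le-1$$
for $E$ large. We fix $E$ and then $R_0$, so that all the above holds for $|\delta|>R_0$. Then $v_\beta\in V[R']$ with $R'^2=|\delta|^2-1$. Statement (i) follows from (\ref{step}) by induction.

In the situation of (ii), $(z_\delta-z_\delta(\gl))^m=0$ on $V$. Hence the inverse of $z_\delta$ is given by an element of $\cZ$ of bounded order, whose coefficients are polynomially bounded in $|\delta|+|\gl|$. By (\ref{elliptic}), every operator used above is polynomially bounded in $|\delta|+|\gl|$, in both norms. Hence (\ref{step}) gives
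$$q(v)\le C(1+|\delta|+|\gl|)^NA(R')\,p(v).$$
The number $A(R)$ is attained on a highest weight vector, since both norms are $K$-invariant and Hermitian. We obtain (ii) after at most $R^2$ iterations.
\end{proof}

\section{A comparison of two norms}

\begin{prop}\label{norms}
Let $R_0$ correspond to $w$ as in Lemma {\rm\ref{lower}}, and let $r$ and $m$ be given. There exist $C$ and $N$ such that
$$A(R)\le\exp\bigl(C(1+|\gl|)^3\bigr)(1+R)^NA(R_0)$$
for all $R$, for every Harish-Chandra module of type $(\gl,m)$ with $\gl\in\cT_w$, and any two norms of growth $r$ on it.
\end{prop}

\begin{proof}
We shall find constants $C_1,C_2$, depending only on $r$ and $m$, such that
\begin{equation}\label{halving}
A(R)\le C_2A(R/2)\qquad\text{for }R\ge C_1(1+|\gl|).
\end{equation}
The proposition follows by iterating this and then applying Lemma \ref{lower}(ii).

For $a\in C_c^\infty(\fg)$ write $a(\xi)=\int\hat a(Y)e^{i\langle\xi,Y\rangle}dY$. Fix $\zeta\in C_c^\infty(\fg)$, with small support and equal to $1$ near $0$. As in \cite{NV}, put
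$$\Op(a)=\int_\fg\zeta(Y/R)\,\hat a(Y)\,\pi(\exp(Y/R))\,dY.$$
In either completion of $V$ we have, in operator norm,
\begin{align}
\|\Op(a)\|&\le C\|\hat a\|_{L^1},\label{op1}\\
\pi(g)\Op(a)\pi(g)^{-1}&=\Op(a\circ\Ad(g)^{-1})+O(1/R),\label{op2}\\
R^{-k}\pi(u)\Op(a)&=\Op(\sigma_ua)+O(1/R).\label{op3}
\end{align}
Here $u\in U(\fg)$ has order $k$, and $\sigma_u(\xi)$ is its symbol evaluated at $i\xi$. The constants depend only on $a,g,u$ and $r$. Formula (\ref{op2}) is a change of variables. Formula (\ref{op3}) follows by partial integration, because in the coordinate $Y$ a right invariant vector field, divided by $R$, is constant up to terms $O(|Y|/R)$.

Let $v\in V[R]$ with $R\ge1+|\gl|$. By (\ref{elliptic}), $q(\pi(\exp(Y/R))v-v)\le C|Y|q(v)$ on the support of $\zeta(Y/R)$. Take $a$ to be a large dilate of a function with value $1$ at the origin. Then, for $R$ large,
\begin{equation}\label{approx}
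q(v-\Op(a)v)\le\tfrac14q(v).
\end{equation}

Let $z_j$ be generators of $\cZ$, of orders $d_j$. The common zero set of their symbols $\sigma_j$ in $\fg$ is the nilpotent cone. By the Jacobson-Morozov theorem, each nilpotent element is carried by some element of $G$ into the ball $|\xi|<1/4$, for the Euclidean norm defined by $\theta$. By a partition of unity we obtain a finite decomposition
$$a=\sum_ia_i\circ\Ad(g_i)+\sum_j\sigma_j^mb_j.$$
Here $g_i\in G$, the functions $a_i,b_j$ are in $C_c^\infty(\fg)$, and the $a_i$ are supported in $|\xi|<1/4$. These data depend only on $r$ and $m$.

Since $(z_j-z_j(\gl))^m$ annihilates $V$ and $|z_j(\gl)|\le C(1+|\gl|)^{d_j}$, formula (\ref{op3}) gives
$$\|\Op(\sigma_j^mb_j)\|\le C(1+|\gl|)/R.$$
Let $\mathrm{pr}$ be the orthogonal projection onto $V[R/2]$. The symbol of $\Omega_K$ is $|\xi_\fk|^2$. By (\ref{op3}) and (\ref{op1}), for every $k$,
$$\|(1-\mathrm{pr})\Op(a_i)\|\le4^k\|R^{-2k}\Omega_K^k\Op(a_i)\|\le Ck^{\dim\fg+1}4^{-k}+C_k/R.$$
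We choose $k$ large, and then $C_1$ large. Together with (\ref{op2}) and (\ref{approx}), these estimates give
$$q\Bigl(v-\sum_i\pi(g_i)^{-1}v_i\Bigr)\le\tfrac12q(v),\qquad v_i=\mathrm{pr}\,\Op(a_i)\pi(g_i)v\in V[R/2].$$
The vectors $v_i$ are the same in the two completions, because $K$-finite matrix coefficients depend only on $V$. Hence $p(v_i)\le Cp(v)$, and
$$q(v)\le C\sum_iq(v_i)\le C_2A(R/2)\,p(v).$$
This is (\ref{halving}).
\end{proof}

We now combine Propositions \ref{cauchy} and \ref{norms}. Write $\cE_i=\cE(X_i)$.

\begin{lem}\label{extend}
Let $w$, $m$ and $\eps>0$ be given. There exist $C$, finite sets $S_i\subset\cE_i$ and continuous seminorms $\mathsf s_i$ on $\cS(X_i)$ with the following property. Let $\beta$ be a $(\fg,K)$-invariant bilinear form on $\cE_1\times\cE_2$, of type $(\gl,m)$ in the first variable, with $\gl\in\cT_w$. Then there is a relative character $J_\beta$ such that
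\begin{gather}
J_\beta(\Theta_te_1,\Theta_te_2)=\beta(e^{2t\Omega}e_1,e_2)\qquad(t>0,\ e_i\in\cE_i),\label{Jdata}\\
|J_\beta(f_1,f_2)|\le\exp(Ce^{\eps|\gl|})\max_{S_1\times S_2}|\beta|\ \mathsf s_1(f_1)\,\mathsf s_2(f_2).\label{Jbound}
\end{gather}
\end{lem}

In (\ref{Jdata}), $e^{2t\Omega}$ acts through the finite dimensional algebra $\cZ/I_\gl^m$.

\begin{proof}
Let $V_i$ be the quotient of $\cE_i$ by the kernel of $\beta$. By Lemma \ref{complete} these are Harish-Chandra modules, and $\beta$ puts them in duality. Let $R_0$ be as in Lemma \ref{lower}. By part (i) of that lemma, $V_i$ is generated by $V_i[R_0]$. Let $r$ and $S_i$ be given by Proposition \ref{cauchy} for $R_0$, and let $A_0=\exp(Ce^{\eps|\gl|})$ be the factor which appears there.

Each $v\in V_1$ is a $K$-finite and $\cZ$-finite functional on $\cE_2$. By Proposition \ref{cauchy} it is the Cauchy data of a function on $X_2$, which we also denote by $v$. By uniqueness this defines an embedding of $(\fg,K)$-modules. It maps $V_1[R_0]$ into $L^2_{-r}(X_2)$. It therefore maps all of $V_1$ into this space, because $K$-finite and $\cZ$-finite vectors of a Hilbert representation are analytic. We obtain a norm $q$ of growth $r$ on $V_1$. In the same way $V_2\subset L^2_{-r}(X_1)$ carries a norm $q'$. Let $p$ be the norm on $V_1$ dual to $q'$. For $v\in V_1[R_0]$,
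$$q(v)\le A_0\max_{e_2\in S_2}|\beta(v,e_2)|\le A_0\,p(v)\max_{e_2\in S_2}q'(e_2)\le A_0^2\,p(v)\max_{S_1\times S_2}|\beta|.$$

For a $K$-finite $f_1\in\cS(X_1)$, define $v(f_1)\in V_1$ by
$$\beta(v(f_1),v')=\int_{X_1}f_1v'\,dx,\qquad v'\in V_2.$$
Then $p(v(f_1))\le\|f_1\|_r$. Put $J_\beta(f_1,f_2)=\int_{X_2}v(f_1)f_2\,dx$. We apply Proposition \ref{norms} to each isotypic component of $f_1$, and obtain (\ref{Jbound}) with
$$\mathsf s_1(f_1)=\|(1+\Omega_K)^Nf_1\|_r,\qquad\mathsf s_2(f_2)=\|f_2\|_r.$$
Hence $J_\beta$ extends to an element of $\cB$. By the Casselman-Wallach theorem the two embeddings extend to the smooth globalizations. Evaluation at the base points gives functionals $\eta_1$, $\eta_2$, and $J_\beta$ is the associated relative character. Finally, $v(\Theta_te_1)$ is the class of $e^{t\Omega}e_1$, and $\int v\,\Theta_te_2\,dx=\beta(e^{t\Omega}v,e_2)$. This gives (\ref{Jdata}).
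\end{proof}

\section{Proof of Theorem \ref{packet}}

Let $T\in\cB_\cI$ be carried by $\cT_w$, and fix $t>0$. Let $\cG$ be the space of $(\fg,K)$-coinvariants of $\cE_1\otimes\cE_2$, modulo the images of the elements of $\cI$. We write $[e_1,e_2]$ for the class of $e_1\otimes e_2$, and let $\cZ$ act on the first factor.

Let $R_0$ be given by Lemma \ref{lower} for the tube $\cT_{w+3}$. Let $\cG_0\subset\cG$ be the image of $\cE_1[R_0]\otimes\cE_2$. By $K$-invariance it equals the image of $\cE_1[R_0]\otimes\cE_2[R_0]$. The action of $\cZ$ on the second factor can be transferred to the first. Hence $\cG_0$ is finitely generated over $\cZ$, by Lemma \ref{complete}. Choose generators $x_1,\dots,x_p$, a matrix of relations $\Gamma$, and Noetherian operators $(V_j,\cN_j)$.

For a holomorphic function $a$ of polynomial growth on $\cT_{w+1}$, put
$$F(a,[e_1,e_2])=T_{a^\natural}(\Theta_te_1,\Theta_te_2).$$
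This is well defined on $\cG$, and $F(za,x)=F(a,zx)$ for $z\in\cZ$. Hence the functional
$$F(a_1,\dots,a_p)=\sum_iF(a_i,x_i)$$
annihilates $\Gamma c$ for every $c$ of polynomial growth on $\cT_{w+1}$. Let $\mathbf a=(a_1,\dots,a_p)$ be holomorphic and rapidly decreasing on $\cT_{w+3}$. By Lemma \ref{EP} with $U=\cT_{w+1}$, and by Definition \ref{carried}(ii),
$$|F(\mathbf a)|\le C\max_j\sup_{V_j\cap\cT_{w+2}}|\cN_j\mathbf a|.$$
The functions $\cN_j\mathbf a$ vanish at infinity on $V_j\cap\overline{\cT_{w+2}}$. By the theorems of Hahn-Banach and Riesz, there are finite measures $\nu_j$ on these sets such that
\begin{equation}\label{rep}
F(a,x)=\sum_j\int\cN_j(ax)(\gl)\,d\nu_j(\gl)
\end{equation}
for all $x\in\cG_0$ and all rapidly decreasing holomorphic functions $a$ on $\cT_{w+3}$.

Now let $x\in\cG$ be arbitrary. By Lemma \ref{lower}(i) there is $z\in\cZ$ with $|z|\ge1$ on $\cT_{w+3}$ and $zx\in\cG_0$. We define $\cN_j(ax)=\cN_j((a/z)\,zx)$. This is independent of the choice of $z$. Since $F(a,x)=F(a/z,zx)$, formula (\ref{rep}) holds for all $x\in\cG$.

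We take $a=\omega_t$. For $\gl\in V_j\cap\overline{\cT_{w+2}}$ put
$$\beta_{j,\gl}(e_1,e_2)=\cN_j(\omega_t[e_1,e_2])(\gl).$$
This is an invariant form of type $(\gl,m)$, with $m$ independent of $\gl$. On a fixed finite set of pairs it is at most $C(1+|\gl|)^N\sup_{B(\gl,1)}|\omega_t|$, by Cauchy's estimates. Let $J_{j,\gl}$ be the relative character given by Lemma \ref{extend}, with $\eps$ as in (\ref{outer}). By (\ref{outer}) and (\ref{Jbound}),
\begin{equation}\label{unif}
|J_{j,\gl}(f_1,f_2)|\le C\,\mathsf s_1(f_1)\,\mathsf s_2(f_2),
\end{equation}
with $C$ independent of $\gl$. By (\ref{Jdata}),
\begin{equation}\label{values}
J_{j,\gl}(\Theta_te_1,\Theta_te_2)=\cN_j(a_t[e_1,e_2])(\gl).
\end{equation}

It follows from (\ref{unif}), (\ref{values}) and Lemma \ref{dense} that $J_{j,\gl}$ belongs to $\cB_\cI$ and depends continuously on $\gl$. Hence
$$T'=\sum_j\int J_{j,\gl}\,d\nu_j(\gl)$$
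is a wave packet in $\cB_\cI$. By (\ref{values}) and (\ref{rep}),
$$T'(\Theta_te_1,\Theta_te_2)=F(a_t,[e_1,e_2])=T_{a_t}(\Theta_te_1,\Theta_te_2).$$
Thus $T'=T_{a_t}$, again by Lemma \ref{dense}. This proves Theorem \ref{packet}, and with it Theorem \ref{main} and Corollary \ref{kernel}.\qed

\section{Distributions of arbitrary growth}

\begin{cor}
The relative characters are weakly dense in the space of all $H_2$-invariant distributions on $G/H_1$.
\end{cor}

\begin{proof}
By Theorem \ref{main} it suffices to approximate an invariant distribution $T$ by tempered invariant ones. Embed $\bX_1$ as a closed orbit in a real representation. The map from $X_1$ to this representation is proper. Let $\mathsf p\colon X_1\to\R^k$ be given by generators of the $H_2$-invariant polynomials. Let $\zeta\in C_c^\infty(\R^k)$ be equal to $1$ near $0$. The invariant distributions $\zeta(\mathsf p/n)T$ converge to $T$. So we may assume that $T$ is supported in $\mathsf p^{-1}(B)$, with $B$ a closed ball.

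By \cite{RS}, the closure of every $H_2$-orbit contains a vector of minimal length, and the minimal vectors with invariants in $B$ form a compact set. Hence there is a relatively compact, open, semialgebraic set $U\subset X_1$ which meets every $H_2$-orbit in $\mathsf p^{-1}(B)$. Fix an algebraic norm $\|\cdot\|$ on $G$. The function
$$x\mapsto\inf\{\|h\|\mid h\in H_2,\ hx\in U\}$$
on $\mathsf p^{-1}(B)$ is semialgebraic and locally bounded. It is therefore at most $Ce^{Nl(x)}$.

Fix a compact neighborhood $B_0$ of $e$ in $G$. For $x\in\mathsf p^{-1}(B)$ and such an element $h$, the set $h^{-1}B_0U$ contains $\exp(Y)x$ for all $|Y|\le ce^{-N'l(x)}$. The distribution $T$ has finite order on $B_0\overline U$. By invariance it has the same order on this neighborhood of $x$, with constants which grow at most exponentially in $l(x)$. By a partition of unity, $T$ is tempered.
\end{proof}

\end{document}
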